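\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{ccote}[thm]{}
\numberwithin{equation}{section}

\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calc}{\mathcal{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Exact fillings of circle bundles and isotropy representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the lens space $S^5/\bbz_k$, with its standard contact structure, has an exact symplectic filling for every $k\geq 4$. Thus the link of a rigid quotient singularity can bound a Liouville domain. The filling is a disc bundle over $\bbc P^2$. More generally, for disc bundles over toric surfaces we give a criterion for deforming the standard symplectic form to an exact one, in terms of the isotropy representation of the bundle. We also find exactly fillable Boothby--Wang bundles over every closed integral symplectic $4$-manifold, and symplectic forms on projective toric threefolds which fail the hard Lefschetz property.
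\end{abstract}
\maketitle

\section*{Introduction}

This paper is about symplectic fillings of circle bundles. A \emph{strong filling} of a cooriented contact manifold $(Y,\xi)$ is a compact symplectic manifold $(W,\Omega)$ with oriented boundary $Y$, such that $\Omega$ has a primitive near $Y$ which restricts to a positive contact form for $\xi$. The filling is \emph{exact}, and $W$ is called a Liouville domain, if this primitive is defined on all of $W$. Stein fillings are exact, and so are Milnor fibres of smoothings of isolated singularities.

If a non-trivial finite group $G\subset U(n)$ acts freely on $S^{2n-1}$, the link $S^{2n-1}/G$ is strongly filled by a resolution of $\bbc^n/G$. For $n=2$ it also has a Stein filling \cite{BO}. For $n\geq 3$ the singularity is rigid, by a theorem of M.~Schlessinger \cite{Sch}, and the question arises whether this rigidity has a symplectic counterpart: \emph{can such a link have an exact filling when $n\geq 3$?}

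All the earlier results that we know of are negative. Stein fillings of lens spaces are excluded by a topological argument of Y.~Eliashberg, S.~S.~Kim and L.~Polterovich \cite{EKP} (see also \cite{PP}, \cite{BCS}). Eliashberg's conjecture that $\bbr P^{2n-1}$ has no exact filling for $n\geq3$ was proved by Z.~Zhou \cite{Z1}, \cite{Z2}, and for odd $n$ also by P.~Ghiggini and K.~Niederkr\"uger-Eid \cite{GN}. Zhou obtains the same conclusion for many other terminal quotient singularities, including all those with $n=3$. We answer the question affirmatively. Let $\bbz_k$ act on $\bbc^3$ by scalars.

\begin{thma}
For every $k\geq 4$, the standard contact structure on $S^5/\bbz_k$ has an exact filling, diffeomorphic to the disc bundle of $\calo(-k)$ over $\bbc P^2$.
\end{thma}

These lens spaces are Boothby--Wang bundles. If $L$ is a Hermitian line bundle with symplectic curvature over a closed manifold $Z$, we denote by $W(L)$ the unit disc bundle of $L^{-1}$ and by $Y(L)$ its boundary. The connection is a contact form on $Y(L)$, and $W(L)$ is a strong filling with a standard symplectic form (see \ref{discb}). This form is not exact, since the zero section is symplectic.

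When $Z$ is a toric surface, we use the description of equivariant bundles by isotropy representations, due to I.~Hambleton and J.-C.~Hausmann \cite{HH}. An equivariant line bundle $L$ is determined by its weights at the fixed points. For each edge $e$ of the orbit polygon, the difference of the weights at the two ends gives the degree $k_e$ of $L$ on the invariant sphere $C_e$ above $e$ \cite[\S5.3]{HH}. Let $d_e$ be the self-intersection of $C_e$. Theorem~A is a special case of the following criterion.

\begin{thmb}
Let $Z$ be a smooth projective toric surface, and let $L$ be a line bundle on $Z$ with $k_e\geq 2$ for all $e$. The standard symplectic form on $W(L)$ can be deformed, through strong fillings of $Y(L)$, to an exact filling if and only if $k_e\geq d_e+3$ for every edge $e$.
\end{thmb}

Other bases are reached by pulling back the filling of Theorem~A, or by repeating its construction.

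\begin{thmc}
The disc bundle $W(L^k)$ carries an exact symplectic form filling $Y(L^k)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $Z$ is a smooth projective surface, $L$ is ample and globally generated, and $k\geq 4$;
\item[(ii)] $Z$ is a smooth projective surface, $L$ is ample, and $k$ is large enough;
\item[(iii)] $(Z,F)$ is any closed symplectic $4$-manifold, $c_1(L)$ lifts $[F/2\pi]$, and $k$ is a large enough multiple of $4$.
\end{enumerate}
\end{thmc}

The three theorems are proved in Section~\ref{S-toric}. The method is to use a holomorphic foliation. An $L$-valued holomorphic $1$-form $\theta$ defines a foliation with normal bundle $L$, so that $L$ is equivariant under the local flows along the leaves. The degree of $L$ on an invariant cycle is then carried by the isotropy at the zeros of $\theta$ (compare the formula for $k_e$ in \cite{HH}). In Section~\ref{S-iso} we use this to find forms $\theta$ with no invariant cycle at all. There is then an exact form which is positive along the leaves. In Section~\ref{S-exact} we show that the missing transverse positivity is supplied by coupling $\theta$ to the fibre of $W(L)$.

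Several ingredients are classical. The duality between cycles and exact forms is due to D.~Sullivan \cite{Su}. The localisation formulas are those of Bott, Baum--Bott \cite{BB} and Camacho--Sad \cite{CS}. Section~\ref{S-iso} adapts to other surfaces arguments which, for $\bbc P^2$, go back to J.-P.~Jouanolou \cite{Jo}, A.~Lins Neto \cite{LN} and Camacho--Lins Neto--Sad \cite{CLS} (see also \cite{CP}). Holomorphic $2$-forms were used to remove holomorphic curves by J.~Lee and T.~Parker \cite{LP}, and hyperbolic dynamics was used to build non-Stein Liouville domains by D.~McDuff \cite{Mc} and Y.~Mitsumatsu \cite{Mi}. The new step is Proposition~\ref{construction}.

In Section~\ref{S-comp} we compare our results with complex geometry, and obtain symplectic forms on toric threefolds whose classes correspond to twisted polytopes. We do not decide whether $S^5/\bbz_3$ has an exact filling, and we give no example with $n\geq 4$.

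\tableofcontents

\section{Preliminaries}

We fix the notation and recall two standard tools. Forms on the base of a bundle are pulled back to the total space without change of name.

\begin{ccote}\label{discb}\emph{Disc bundles}.
Let $(Z,F)$ be a closed symplectic $4$-manifold, and let $L$ be a Hermitian line bundle with a unitary connection $\nabla$ of curvature $-iF$. In a local unitary frame of $L^{-1}$, let $p$ be the fibre coordinate and write the connection as $d+iA$, so that $dA=F$. Put
$$
\zeta=dp+iAp,\qquad b=\tfrac12|p|^2,\qquad \alpha=\im(\zeta/p).
$$
The form $\alpha$ is globally defined off the zero section, and $d\alpha=F$. The form $b\alpha=\frac12\im(\bar p\,\zeta)$ is smooth on $W(L)=\{b\leq\frac12\}$, and
\begin{equation}\label{dba}
d(b\alpha)=\tfrac i2\,\zeta\wedge\bar\zeta+bF .
\end{equation}
The contact structure of $Y(L)$ is $\ker\alpha$. By Gray's theorem, it does not depend up to isotopy on the connection with curvature $-iF$. The \emph{standard form} on $W(L)$ is $d(b\alpha)+F$.

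When $Z$ is a projective surface and $L$ is ample, we take $\nabla$ to be a Chern connection with $F$ a K\"ahler form. The standard form is then K\"ahler. For $Z=\bbc P^2$ and $L=\calo(k)$, the contact manifold $Y(L)$ is the standard $S^5/\bbz_k$.
\end{ccote}

\begin{ccote}\label{fibred}\emph{Fibred forms}.
A $2$-form $\Omega$ on $W(L)$ is \emph{fibred} if it restricts to the standard area form on each fibre. At a point $w$ above $x\in Z$, the $\Omega$-orthogonal complement of the fibre then projects isomorphically onto $T_xZ$. So $\Omega$ induces a $2$-form $R_w$ on $T_xZ$, its \emph{horizontal part}, and $\Omega$ is non-degenerate at $w$ if and only if $R_w$ is. Adding to $\Omega$ a form on $Z$ adds the same form to $R$. Pulling $\Omega$ back by a bundle map over $f\colon Z'\to Z$ replaces $R$ by $f^*R$.

A real $2$-form on a complex vector space is called \emph{taming} if it is positive on every complex line. It need not be of type $(1,1)$. A taming form is non-degenerate and induces the complex orientation.
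\end{ccote}

\begin{ccote}\label{cycles}\emph{Invariant cycles}.
Let $L$ be an ample line bundle on a smooth projective surface $Z$, and let $\theta\in H^0(Z,\Omega^1_Z\otimes L)$. Denote by $\bbp(TZ)$ the space of complex tangent lines, and by $\calc\subset\bbp(TZ)$ the compact set of lines on which $\theta$ vanishes. It contains all the lines at a zero of $\theta$. A $2$-form $\beta$ on $Z$ gives a function $\beta/F$ on $\bbp(TZ)$, by restricting both forms to each line.

An \emph{invariant cycle} of $\theta$ is a closed current of the form
$$
T(\beta)=\int_{\calc}(\beta/F)\,d\nu ,
$$
where $\nu$ is a non-zero finite positive measure on $\calc$. It is a closed positive $(1,1)$-current, and $T(F)>0$.
\end{ccote}

The metric on $L$ makes $\frac i2\theta\wedge\bar\theta$ a real $2$-form on $Z$. The following lemma is Sullivan's duality argument \cite{Su}.

\begin{Lemma}\label{sullivan}
If $\theta$ has no invariant cycle, there is a real $1$-form $\lambda$ on $Z$ such that $d\lambda+\frac i2\theta\wedge\bar\theta$ is taming everywhere.
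\end{Lemma}

\begin{proof}
The functions $d\lambda/F$ form a linear subspace of $C^0(\calc)$. Suppose that it misses the open convex cone of strictly positive functions. By the Hahn--Banach and Riesz theorems, it is then annihilated by a non-zero positive measure, which defines an invariant cycle. Hence $d\lambda/F>0$ on $\calc$ for some $\lambda$, and so on an open neighbourhood $U$ of $\calc$ in $\bbp(TZ)$.

The function $\frac i2\theta\wedge\bar\theta/F$ is non-negative, and has a positive lower bound on the compact complement of $U$. It suffices to multiply $\lambda$ by a small positive constant.
\end{proof}

\section{Exact forms on disc bundles}\label{S-exact}

In this section $L$ is an ample line bundle on a smooth projective surface $Z$, and $\theta\in H^0(Z,\Omega^1_Z\otimes L)$ has no invariant cycle. We fix $\lambda$ as in Lemma~\ref{sullivan}.

\subsection{The construction}
Since $p$ takes values in $L^{-1}$, the product $p\,\theta$ is a globally defined complex $1$-form on $W(L)$. Choose a smooth function $\chi(b)$ equal to $1$ for $b\leq\frac18$ and to $0$ for $b\geq\frac14$. Define
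\begin{equation}\label{ansatz}
\Lambda_t=b\alpha+\chi(b)\big(t\re(p\,\theta)+t^2\lambda\big),\qquad
\Omega_{t,s}=d\Lambda_t+sF .
\end{equation}
The forms $\Omega_{t,s}$ are closed. They are fibred, because $\theta$ and $\lambda$ vanish on the fibres.

\begin{Proposition}\label{construction}
There is $t_0>0$ such that the horizontal part of $\Omega_{t,s}$ is taming at every point of $W(L)$, whenever $0\leq t\leq t_0$, $s\geq 0$ and $(t,s)\neq(0,0)$. In particular, $d\Lambda_{t_0}$ is an exact filling of $Y(L)$, and it is joined to the standard form by a path of strong fillings.
\end{Proposition}

\begin{proof}
Consider first the region $b\leq\frac18$. In a local unitary frame,
$$
d(p\,\theta)=\zeta\wedge\theta+p\,d_\nabla\theta .
$$
Put $\zeta_t=\zeta+it\bar\theta$. Then
$$
\tfrac i2\,\zeta_t\wedge\bar\zeta_t
=\tfrac i2\,\zeta\wedge\bar\zeta+t\re(\zeta\wedge\theta)-t^2\,\tfrac i2\,\theta\wedge\bar\theta .
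$$
Together with \eqref{dba}, this gives $\Omega_{t,s}=\frac i2\zeta_t\wedge\bar\zeta_t+R$, where
\begin{equation}\label{horizontal}
R=(b+s)F+t^2\big(d\lambda+\tfrac i2\,\theta\wedge\bar\theta\big)+t\re(p\,d_\nabla\theta).
\end{equation}
The orthogonal complement of the fibre is $\ker\zeta_t$, so $R$ is the horizontal part.

As $\theta$ is holomorphic and $\nabla$ is a Chern connection, $d_\nabla\theta$ has type $(2,0)$. The last term of \eqref{horizontal} therefore vanishes on complex lines. The first two terms are non-negative on complex lines; the first is positive if $s>0$, and the second if $t>0$. Hence $R$ is taming.

On the compact region $b\geq\frac18$, the horizontal part of $\Omega_{t,0}$ converges uniformly to $bF$ as $t\to0$. It is therefore taming for $0\leq t\leq t_0$, with $t_0$ small, and it remains so after adding $sF$.

Finally, $\Lambda_t=b\alpha$ and $\Omega_{t,s}=d((b+s)\alpha)$ near the boundary. So all these forms are strong fillings of $Y(L)$, and $\Omega_{t_0,0}$ is an exact filling. The required path is $\Omega_{(1-s)t_0,\,s}$, for $0\leq s\leq1$.
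\end{proof}

\subsection{Pull-backs}
The taming property is open, which allows us to pull the filling back by maps that are only approximately holomorphic.

\begin{Proposition}\label{pullback}
There is $\varepsilon>0$ with the following property. Let $(Z',F')$ be a closed symplectic $4$-manifold, and let $f\colon Z'\to Z$ be a smooth map with $f^*[F]=[F']$. Suppose that, at each $x\in Z'$, the differential $df$ is complex linear for
\begin{enumerate}
\item[(a)] a complex structure $J_1$ on $T_xZ'$ tamed by $F'$, and
\item[(b)] a complex structure $J_2$ on $T_{f(x)}Z$ within $\varepsilon$ of the given one.
\end{enumerate}
Then $W(f^*L)$ carries an exact symplectic form which fills the contact structure defined by $F'$ on $Y(f^*L)$.
\end{Proposition}

\begin{proof}
Let $R$ be the horizontal part of $d\Lambda_{t_0}$. By compactness, there are $0<c<\frac12$ and $\varepsilon>0$ such that $F$ and all the forms $R_w-cF$ tame every $J_2$ as in (b).

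Let $\hat f\colon W(f^*L)\to W(L)$ be the bundle map, and write $F'-f^*F=d\gamma$. Put $\Lambda'=\hat f^*\Lambda_{t_0}+c\gamma$. By \ref{fibred}, the form $d\Lambda'$ is fibred, with horizontal part
$$
f^*(R-cF)+cF' .
$$
This tames $J_1$, so $d\Lambda'$ is symplectic.

On the boundary, $\Lambda'=\frac12(\hat f^*\alpha+2c\gamma)$. For $2c\leq u\leq1$, the connection form $\hat f^*\alpha+u\gamma$ has differential $(1-u)f^*F+uF'$, which also tames $J_1$. These are therefore contact forms, and the last one has differential $F'$. We conclude by Gray's theorem.
\end{proof}

\section{Isotropy representations of foliations}\label{S-iso}

Let $L$ be an ample line bundle on a smooth connected projective surface $Z$. We write $K$ for the canonical class and $c_2(Z)$ for the Euler characteristic, and we use additive notation in intersection numbers.

\subsection{Definitions}
Let $\theta\in H^0(Z,\Omega^1_Z\otimes L)$ have isolated zeros. Locally, $\theta$ is the contraction of a holomorphic volume form with a vector field $v$, unique up to a unit. The orbits of these vector fields form a foliation. Away from the zeros, $\theta$ identifies the normal bundle of the foliation with $L$.

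A zero $x$ of $\theta$ is fixed by the flow of $v$. The \emph{isotropy representation} at $x$ is the linear part of $v$, an endomorphism of $T_xZ$ defined up to a scalar. The zero is \emph{hyperbolic} if the two eigenvalues are non-zero and their ratio $\mu$ is not real. By Poincar\'e's linearisation theorem, there are then coordinates $(z,w)$ on a bidisc in which the foliation is generated by
\begin{equation}\label{linear}
z\,\partial_z+\mu\, w\,\partial_w .
\end{equation}
The two axes are the only germs of invariant curves at $x$. They are called the \emph{separatrices}. A separatrix is \emph{algebraic} if it is contained in an irreducible compact curve, which is then invariant.

\subsection{Localisation}
We first show that an invariant cycle must pass through a fixed point.

\begin{Proposition}\label{localisation}
Suppose that all the zeros of $\theta$ are hyperbolic. If $\theta$ has an invariant cycle, then some separatrix is algebraic.
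\end{Proposition}

\begin{proof}
Let $T$ be an invariant cycle. Away from the zeros, $T$ is given by integration along the leaves against a locally finite transverse measure, invariant under holonomy \cite{Su}.

Consider a chart \eqref{linear} and a transversal $\{z=z_0\}$ with $z_0\neq0$. Follow the leaves once around the circle $|z|=|z_0|$, in the direction in which $|w|$ decreases. This holonomy maps the disc $\{|w|<r\}$ onto $\{|w|<qr\}$, where $q=e^{-2\pi|\im\mu|}<1$. The two discs have the same finite measure, so the measure is concentrated at $w=0$. The same holds with $z$ and $w$ exchanged.

Thus, on the punctured bidisc,
$$
T=m_1[w=0]+m_2[z=0],\qquad m_1,m_2\geq0 .
$$
On the whole bidisc, the difference of the two sides is a closed current of order zero supported at the origin. It vanishes, since any $2$-covector at the origin is the value of a compactly supported exact form.

By Siu's theorem \cite{Si}, the points where the Lelong number of $T$ is at least a given $m>0$ form an analytic subset of $Z$ of dimension at most one. So a separatrix with $m_i>0$ is algebraic.

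It remains to exclude the case where the support of $T$ contains no zero. Off the zeros, we can write $d_\nabla\theta=-\gamma\wedge\theta$ for a smooth complex $1$-form $\gamma$. Cutting $\gamma$ off near the zeros gives a connection $\nabla'=\nabla+\gamma$ on $L$, not necessarily unitary, with $d_{\nabla'}\theta=0$ near the support of $T$. There its curvature $\Theta$ satisfies $\Theta\wedge\theta=0$. Hence $\Theta$ is divisible by $\theta$ and vanishes on the leaves, so that $T(\Theta)=0$. But $i\Theta-F$ is exact and $T(F)>0$, a contradiction.
\end{proof}

When every separatrix is algebraic, the isotropy representations determine the class of their union.

\begin{Lemma}\label{allsep}
Suppose that all the zeros of $\theta$ are hyperbolic. Let $D$ be a reduced compact invariant curve, with $r$ irreducible components, which contains all the separatrices. Then $D$ is numerically equivalent to $L$, and
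\begin{equation}\label{ineq}
c_2(Z)+\tfrac12\,L\cdot(K+L)\leq r .
\end{equation}
\end{Lemma}

\begin{proof}
The singular points of $D$ are exactly the zeros of $\theta$, and they are nodes. Let $\mu_x$ be the ratio of the eigenvalues at the zero $x$. The formulas of Baum--Bott and Camacho--Sad (see \cite[Chapter~3]{Br}) state respectively that
$$
L^2=\sum_x\big(2+\mu_x+\mu_x^{-1}\big)
\qquad\text{and}\qquad
D^2=\sum_x\big(2+\mu_x+\mu_x^{-1}\big).
$$
If $g$ is a local equation of $D$, then $\theta/g$ has logarithmic poles along $D$, with nowhere vanishing residue on each branch; at a node this is seen from \eqref{linear}. The residue trivialises $L\otimes\calo(-D)$ on the normalisation of $D$, so $L\cdot D=D^2$. It follows that $(L-D)\cdot L=(L-D)^2=0$. By the Hodge index theorem, $L-D$ is numerically trivial.

The number of nodes of $D$ is
$$
N=c_2(\Omega^1_Z\otimes L)=c_2(Z)+L\cdot(K+L).
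$$
By adjunction, the sum of the geometric genera of the components of $D$ is $\frac12D\cdot(K+D)+r-N$. This is non-negative, which gives \eqref{ineq}.
\end{proof}

\subsection{Generic forms}

\begin{Proposition}\label{generic}
Suppose that $\Omega^1_Z\otimes L$ is globally generated, and that its global sections span the $1$-jets at every point of a non-empty Zariski open set $O\subset Z$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] Some $\theta\in H^0(Z,\Omega^1_Z\otimes L)$ has no invariant cycle.
\item[(b)] The class of $L$ is numerically equivalent to $rC$, where $C$ is an irreducible curve and the positive integer $r$ satisfies \eqref{ineq}.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $V=H^0(Z,\Omega^1_Z\otimes L)$. By global generation, a general $\theta\in V$ is transverse to the zero section and has no zero on $Z\setminus O$.

At a zero $x$, the derivative $D\theta_x$ is an $L_x$-valued bilinear form on $T_xZ$. A line $\ell$ is an eigenline of the isotropy representation if and only if $D\theta_x(\ell,\ell)=0$. Set
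$$
I=\big\{(\theta,x,\ell)\in V\times\bbp(TO)\ \big|\ \theta(x)=0,\ D\theta_x(\ell,\ell)=0\big\}.
$$
For fixed $(x,\ell)$ these are three independent linear conditions on $\theta$. So $I$ is a vector bundle over the threefold $\bbp(TO)$. In particular, it is irreducible and $\dim I=\dim V$.

The ratio of the eigenvalues is a rational function on $I$. It is not constant, because the $1$-jets are spanned. The set where it is real or undefined therefore has measure zero in $I$, and its image has measure zero in $V$. Hence almost every $\theta$ has only hyperbolic zeros, all lying in $O$.

For $\beta\in H_2(Z;\bbz)$, let $I_\beta\subset I$ consist of the triples for which $\theta$ has an irreducible invariant curve of class $\beta$, passing through $x$, with $\ell$ in its tangent cone. The curves of class $\beta$ form a family of finite type, so $I_\beta$ is constructible by Chevalley's theorem.

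Suppose that no $I_\beta$ is dense in $I$. Their images in $V$ then lie in a countable union of proper subvarieties. So almost every $\theta$ has no algebraic separatrix, and (a) follows from Proposition~\ref{localisation}.

Suppose now that some $I_\beta$ is dense. Then $\dim(I\setminus I_\beta)<\dim V$. So, for almost every $\theta$, each separatrix lies in an irreducible invariant curve of class $\beta$. There is at least one zero, by the Baum--Bott formula, since $L^2>0$. Applying Lemma~\ref{allsep} to the union of these curves gives (b).
\end{proof}

\section{Toric surfaces - Examples}\label{S-toric}

\subsection{The isotropy polygon}
Let $Z$ be a smooth projective toric surface, and let $L$ be an equivariant line bundle with all $k_e>0$. Then $L$ is ample. The weights of its isotropy representation at the fixed points are, with a suitable sign convention, the vertices of a convex lattice polygon $P$, whose edge $e$ has lattice length $k_e$ \cite[\S5.3]{HH}.

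We use the following standard facts (see \cite{Fu}). Each lattice point $m\in P$ gives a section $s_m$ of $L$, which vanishes on $C_e$ unless $m\in e$. The interior lattice points of $P$ give a basis of $H^0(Z,K\otimes L)$. By adjunction,
\begin{equation}\label{adj}
(K+L)\cdot C_e=k_e-d_e-2 .
\end{equation}
So the inequalities $k_e\geq d_e+3$ say exactly that $K+L$ is ample.

\begin{Proposition}\label{torictheta}
If $k_e\geq\max(2,d_e+3)$ for every edge $e$, then some $\theta\in H^0(Z,\Omega^1_Z\otimes L)$ has no invariant cycle.
\end{Proposition}

\begin{proof}
Let $z^a$ be the character of the torus defined by a lattice vector $a$. The form $s_m\,d\log z^a$ is regular on $Z$ as soon as $a$ is parallel to every edge containing $m$.

Let $v$ be a vertex of $P$ with primitive edge vectors $a_1,a_2$, so that the functions $z_i=z^{a_i}$ are coordinates at the corresponding fixed point. Since $k_e\geq2$, the point $v+a_i$ is interior to its edge. Hence $s_{v+a_i}\,d\log z_i=s_v\,dz_i$ is a global section. So $\Omega^1_Z\otimes L$ is generated by its sections at the fixed points. The locus where it is not generated is closed and invariant, and is therefore empty.

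Since $K+L$ is ample, $P$ has three affinely independent interior lattice points $m$. The sections $s_m\,d\log z^a$, for these $m$ and all $a$, span the $1$-jets at each point of the open orbit.

It remains to exclude case (b) of Proposition~\ref{generic}. In that case $C^2\geq1$. The integer $u=C\cdot(K+L)$ is positive, and by adjunction
$$
u=C\cdot(K+C)+(r-1)C^2\geq r-3 .
$$
On the other hand, $c_2(Z)$ is the number of vertices of $P$, so \eqref{ineq} gives $3+ru/2\leq r$. This forces $u=1$ and $r\geq6$, which contradicts $u\geq r-3$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem B]
The condition is sufficient by Propositions~\ref{torictheta} and~\ref{construction}.

For the converse, we use genus zero Gromov--Witten invariants of $W(L)$. They are defined, and are constant along a path of strong fillings, since the maximum principle keeps closed holomorphic curves away from a convex boundary. For an exact form they vanish in every non-zero class. It is therefore enough to find a non-zero invariant for the standard form, assuming that $K+L$ is not ample.

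The cone of curves of $Z$ is generated by the $C_e$. So there is an extremal curve $C=C_e$ with $(K+L)\cdot C\leq0$. By \eqref{adj}, we have $2\leq k_e\leq d_e+2$, and so $d_e\geq0$. By the classification of extremal rays on surfaces, either $Z=\bbc P^2$ and $k_e\in\{2,3\}$, or $C$ is a fibre of a $\bbc P^1$-bundle $q\colon Z\to\bbc P^1$ and $k_e=2$.

For the complex structure of $L^{-1}$, every compact curve lies in the zero section. The stable maps of class $[C]$ are thus the lines, or the fibres of $q$. They form a smooth compact moduli space, with obstruction spaces $H^1(C,L^{-1})$. Its virtual class is dual to the Euler class of the obstruction bundle \cite[\S7.2]{MS}.

In the first case, let $S$ be the tautological bundle of rank two on the dual plane. By Serre duality, the obstruction bundle is $\mathrm{Sym}^{k_e-2}S\otimes\det S$. For $k_e=3$ its Euler number is $c_2(S)+2c_1(S)^2=3$. For $k_e=2$ it has degree $-1$ on the pencil of lines through a point; this is the invariant with one insertion, the pull-back of the point class of $Z$.

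In the second case, $L^{-1}=K_{Z/\bbc P^1}\otimes q^*\calo(-j)$ for an integer $j$, and $4j=L^2>0$. The obstruction bundle is $R^1q_*L^{-1}=\calo(-j)$, so the invariant is $-j\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
For $Z=\bbc P^2$ and $L=\calo(k)$ we have $d_e=1$ and $k_e=k$. Propositions~\ref{torictheta} and~\ref{construction} apply when $k\geq4$.
\end{proof}

\begin{proof}[Proof of Theorem C]
We may assume that $Z$ is connected.

(i) Three general sections of $L$ have no common zero. They define a holomorphic map $f\colon Z\to\bbc P^2$ with $f^*\calo(k)=L^k$. Apply Proposition~\ref{pullback} to the filling of Theorem~A.

(ii) For $k$ large, the sections of $\Omega^1_Z\otimes L^k$ span the $1$-jets everywhere. In case (b) of Proposition~\ref{generic} for $L^k$, we would have $r^2\leq r^2C^2=k^2L^2$. So $r$ would grow at most linearly in $k$, while the left side of \eqref{ineq} grows quadratically. Hence (a) holds for $k$ large, and Proposition~\ref{construction} applies.

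(iii) Fix an almost complex structure $J$ compatible with $F$. We use a theorem of D.~Auroux \cite[Theorem~1 and its proof]{Au}. Given $\varepsilon>0$, for all large $j$ there is a smooth map $f\colon Z\to\bbc P^2$ with $f^*\calo(1)=L^j$ and the following local form. Near each point, $f=\psi^{-1}\circ g\circ\phi$, where $g$ is a holomorphic map of $\bbc^2$. Here $\phi$ and $\psi$ are charts which pull the complex structure of $\bbc^2$ back to within $\varepsilon$ of $J$, and of the complex structure of $\bbc P^2$, respectively.

For $\varepsilon$ small, these pulled back structures satisfy conditions (a) and (b) of Proposition~\ref{pullback}, for the filling $W(\calo(4))$ and the form $F'=4jF$. This gives the result for $k=4j$.
\end{proof}

\subsection{Examples}

\begin{ccote}
Let $Z=\bbc P^1\times\bbc P^1$ and $L=\calo(k,l)$, with $k,l\geq2$. All $d_e$ vanish, so the standard form deforms to an exact one precisely when $k,l\geq3$. The negative half of Theorem~B concerns only this deformation class. For instance, $Y(\calo(2,2))$ has a Stein filling, given by the complement of a quadric in $\bbc P^3$.
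\end{ccote}

\begin{ccote}
Let $Z$ be the blow-up of $\bbc P^2$ at a point, the example drawn in \cite[\S5.3]{HH}. The polygon $P$ is a trapezium. Its edges have $d_e=-1,0,1,0$ and lengths $k_e=a,h,a+h,h$. Theorem~B gives an exact filling whenever $a\geq2$ and $h\geq3$.
\end{ccote}

\begin{ccote}
Let $Z$ be an abelian surface and $L$ an ample line bundle. Then $Y(L^k)$ is a compact quotient of the $5$-dimensional Heisenberg group, with its invariant contact structure. It has an exact filling for all large $k$, by Theorem~C.
\end{ccote}

\section{Comparison with complex geometry}\label{S-comp}

\subsection{Stein fillings}
The fillings of Theorem~A are simply connected and have $H_4\neq0$, so they are not Stein. We recall from \cite{EKP} why $Y=S^5/\bbz_k$ has no Stein filling at all, for $k\geq2$. Such a filling $W$ would be obtained from $Y$ by attaching handles of index at least $3$, so that $\pi_1(W)=\bbz_k$. The classifying map $Y\to B\bbz_k$ would then extend over $W$. This is impossible, since the map is non-zero on $H^4(\,\cdot\,;\bbz)$, while $H^4(W;\bbz)=0$.

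Thus the lens spaces $S^5/\bbz_k$ exhibit three different kinds of behaviour. They are Stein fillable for $k=1$, strongly but not exactly fillable for $k=2$ by \cite{Z1}, and exactly but not Stein fillable for $k\geq4$.

\subsection{Twisted polytopes}
Let $Z$ and $L$ be as in Proposition~\ref{torictheta}, with $F$ invariant under the compact torus. Collapsing the boundary circles of $W(L)$ gives the projective toric threefold $X=\bbp(L^{-1}\oplus\calo)$. It has two disjoint sections, the zero section $Z_0$ and the image $Z_\infty$ of the boundary.

Near the boundary, the forms \eqref{ansatz} are equal to $d((b+s)\alpha)$. They therefore descend to $X$ by symplectic cutting \cite{Le}, and their classes do not depend on $t$. The form $\Omega_{0,s}$ is invariant under the compact torus of $X$. Up to normalisation, the image of its moment map is
$$
\{(y,u)\mid y\in uP,\ \ s\leq u\leq s+\tfrac12\}.
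$$
This is a Delzant polytope for $s>0$, and a pyramid for $s=0$. For $-\frac12<s<0$ it is a twisted polytope in the sense of Y.~Karshon and S.~Tolman \cite{KT}, made of two pyramids joined at their apex.

\begin{Proposition}\label{lefschetz}
There are $\delta>0$ and a continuous path of symplectic forms $\omega_s$ on $X$, for $-\delta\leq s\leq1$, with $[\omega_s]=[\Omega_{0,s}]$ and the following properties.
\begin{enumerate}
\item[(a)] The form $\omega_1$ is a toric K\"ahler form.
\item[(b)] Multiplication by $[\omega_0]$ from $H^2(X;\bbr)$ to $H^4(X;\bbr)$ is not injective.
\item[(c)] For $s<0$, every complex curve in $Z_0$ has negative $\omega_s$-area.
\end{enumerate}
\end{Proposition}

\begin{proof}
Take $\omega_s=\Omega_{(1-s)t_0,\,s}$ for $s\geq0$, and $\omega_s=\Omega_{t_0,s}$ for $s\leq0$. These forms are symplectic for $s\geq0$ by Proposition~\ref{construction}, and so also for small negative $s$. The form $\omega_1$ is toric, hence K\"ahler by Delzant's theorem.

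The restriction of $[\omega_s]$ to $Z_0$ is $s[F]$. This gives (c). It also shows that $[\omega_0]$ annihilates the Poincar\'e dual of $Z_0$, which is non-zero. This gives (b).
\end{proof}

The first simply connected K\"ahler manifold whose K\"ahler form deforms to a symplectic form without the hard Lefschetz property was found by Y.~Cho \cite{Ch}, using a K3 surface. Proposition~\ref{lefschetz} shows that this already happens on the toric threefold $\bbp(\calo(-4)\oplus\calo)$ over $\bbc P^2$, which has $b_2=2$.

In this example the Lefschetz hyperplane theorem fails as well. The symplectic submanifold $Z_\infty=\bbc P^2$ is Poincar\'e dual to a multiple of $[\omega_0]$, but the restriction from $H^2(X)$ to $H^2(Z_\infty)$ is not injective. Symplectic hyperplane sections of tori with non-Weinstein complements were given by E.~Giroux \cite{Gi}.

\end{document}
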